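\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ga}{\mathfrak a}
\newcommand{\Gb}{\mathfrak b}
\newcommand{\Gd}{\mathfrak d}
\newcommand{\Gs}{\mathfrak s}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fG}{\mathfrak G}
\newcommand{\bv}{\mathbf v}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\rest}{{\restriction}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
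\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}

\title[Consistency of $\Gb=\Gs=\aleph_1<\Ga$]{The almost disjointness number may exceed $\Gb=\Gs=\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\Gb=\Gs=\aleph_1<\Ga$ is consistent with ZFC. This answers a question of Brendle and Raghavan.
\end{abstract}

\maketitle

\section{Introduction}

We construct a model which has an unbounded family and a splitting family of size $\aleph_1$, but no maximal almost disjoint family of that size. Recall that
\[
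\Ga=\min\{|\cA|:\cA\subseteq[\omega]^{\aleph_0}\text{ is an infinite maximal almost disjoint family}\}.
\]
The numbers $\Gb$ and $\Gd$ are the least sizes of an unbounded and of a cofinal subset of $({}^\omega\omega,\le^*)$. The number $\Gs$ is the least size of a family of sets such that every infinite subset of $\omega$ is cut into two infinite parts by one of them. In ZFC, $\Gb\le\Ga$ and $\Gb,\Gs\le\Gd$; see \cite{Bl10}.

It is an old problem to determine which cardinal invariants, by being $\aleph_1$, force $\Ga$ to be $\aleph_1$. Shelah \cite{Sh84} showed that $\Gb$ does not, and Guzm\'an and Kalajdzievski \cite{GK21} showed the same for the ultrafilter number. Both models have $\Gs=\aleph_2$. Roitman asked about $\Gd$. Shelah \cite{Sh04} obtained $\aleph_2=\Gd<\Ga$, and recently Pelayo G\'omez \cite{PG26} proved that $\Gd=\aleph_1$ does imply $\Ga=\aleph_1$. Brendle and Raghavan \cite{BR14} had asked whether the weaker assumption $\Gb=\Gs=\aleph_1$ is already enough. Our main result is that it is not.

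\begin{theorem}\label{main}
Assume $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$. Some proper $\aleph_2$-c.c.\ forcing notion forces
\[
\Gb=\Gs=\aleph_1<\Ga=2^{\aleph_0}=\aleph_2 .
\]
\end{theorem}

For $X\subseteq\omega$ put $X^0=X$ and $X^1=\omega\setminus X$. We say that $X$ \emph{block-splits} a partition of $\omega$ into finite intervals if each of $X^0,X^1$ includes infinitely many of the intervals. It block-splits a model if it block-splits all such partitions in the model. By \cite{KW96}, $\Gb=\Gs=\aleph_1$ holds exactly when $\aleph_1$ sets suffice to block-split every partition. Almost all of our work goes into the following single step.

\begin{theorem}\label{step}
Assume CH. Let $\cA$ be an infinite almost disjoint family and let $\bar X=\langle X_\delta:\delta<\omega_1\rangle$ be a sequence of subsets of $\omega$. There is a forcing notion $Q\subseteq\cH(\aleph_2)$ such that:
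\begin{enumerate}
\item[(A)] $Q$ adds an infinite set almost disjoint from all members of $\cA$;
\item[(B)] $Q$ is proper and satisfies the $\aleph_2$-p.i.c.;
\item[(C)] if $M\prec\cH(\chi)$ is countable, $Q,\bar X\in M$, $\delta=M\cap\omega_1$ and $X_\delta$ block-splits $M$, then every $p\in Q\cap M$ has an $(M,Q)$-generic extension which forces that $X_\delta$ block-splits $M[\dot G_Q]$.
\end{enumerate}
\end{theorem}

Our starting point is the method by which Shelah \cite{Sh00} made the covering number of the null ideal have countable cofinality (see \cite{CMU24} for its later development). There a witness is carried through an iteration by finitely additive measures and averages over long finite blocks, in a situation where ultrafilters do not suffice. We use such averages for a different reason: an ultrafilter has to choose between $X^0$ and $X^1$, whereas a measure can give both weight $1/2$.

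Several other ideas are borrowed. The use of almost disjointness in \S2 adapts an argument of \cite{Sh84,Br98}. The iterated relative products of \S3 are modelled on the cubes of Host and Kra \cite{HK05}, and the algebras $\cS^+$ there are canonical bases in the sense of stability theory, cf.\ \cite{BY06}. The side conditions of \S4 are due to Todor\v cevi\'c \cite{To85}, in the form given by Asper\'o and Mota \cite{AM15a,AM15b}.

\begin{notation}\leavevmode
\begin{itemize}
\item $\alpha,\beta,\delta,\zeta,\eta$ are ordinals, $e\in\{0,1\}$, and $\chi$ is a large regular cardinal.
\item $\cH(\chi)$ is the family of sets of hereditary cardinality $<\chi$.
\item Sets and elements of measure algebras are identified with their indicator functions. We write $m(f)$ for the integral of $f$ with respect to $m$.
\item $\bE[\,\cdot\,|\,\cC]$ is conditional expectation. Subalgebras of a probability algebra are complete unless they have the form $\bB\cap N$. On relatively independent products of probability algebras see \cite[\S458]{Fr}.
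\end{itemize}
\end{notation}

\section{Preliminaries}

Here we build a finitely additive measure which vanishes on $\cA$. Until Theorem \ref{step} is proved we assume:

\begin{hypothesis}\label{hyp}
CH holds, and $\cA$, $\bar X$ are as in Theorem \ref{step}. The ideal generated by $\cA$ and the finite sets is $I$. The sequence $\langle f_\zeta:\zeta<\omega_1\rangle$ lists the strictly increasing members of ${}^\omega\omega$.
\end{hypothesis}

A \emph{happy family} is a nonempty, upward closed, partition regular family $\cH\subseteq[\omega]^{\aleph_0}$ with the following property. Whenever $A_0\supseteq A_1\supseteq\cdots$ are in $\cH$, some $\{k_0<k_1<\cdots\}\in\cH$ satisfies $k_0\in A_0$ and $k_{i+1}\in A_{k_i+1}$ for all $i$.

\begin{fact}\label{MP}\leavevmode
\begin{enumerate}
\item (Mathias \cite{Ma77}) If $\cH$ is happy and $\mathcal X\subseteq[\omega]^{\aleph_0}$ is closed, then for some $A\in\cH$ the set $[A]^{\aleph_0}$ is included in $\mathcal X$ or disjoint from it.
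\item (Pt\'ak \cite{Pt63}) Let $\cF$ be a family of finite sets, closed under subsets. Let $A$ be infinite, and assume that no infinite $A'\subseteq A$ has $[A']^{<\aleph_0}\subseteq\cF$. Then for each $\sigma>0$ there is a finitely supported probability $\lambda$ on $A$ with $\lambda(a)<\sigma$ for all $a\in\cF$.
\end{enumerate}
\end{fact}

\begin{definition}\leavevmode
\begin{enumerate}
\item A \emph{weight} is a finitely supported probability measure on $\omega$. A \emph{block sequence} is a sequence $\bar m=\langle m_k:k<\omega\rangle$ of weights with $\max\supp m_k<\min\supp m_{k+1}$.
\item A block sequence \emph{condenses} $\bar m$ if all but finitely many of its members are convex combinations of members of $\bar m$. This relation is transitive.
\item A set (or sequence) of weights is \emph{free} if for all $B\in I$, $n<\omega$ and $\varepsilon>0$ it has a member $m$ with $\min\supp m>n$ and $m(B)<\varepsilon$.
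\item For increasing $f$ and finite nonempty $a\subseteq\omega$ let
\[
U_f(a)=\{i: f(i)\ge\min a\text{ and }i\le f(\max a)\}.
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{free}
Let $\Pi_0\supseteq\Pi_1\supseteq\cdots$ be free sets of weights.
\begin{enumerate}
\item There are block sequences $\bar n^j$ $(j<\omega)$ with $n^j_k\in\Pi_k$ such that for every $B\in I$ there is $j$ with $\lim_k n^j_k(B)=0$.
\item There is a free block sequence $\bar m$ such that $m_0\in\Pi_0$ and $m_{k+1}\in\Pi_{1+\max\supp m_k}$. In particular $m_k\in\Pi_k$.
\item If $\bar m$ is a free block sequence, then $\{A:\bar m\rest A\text{ is free}\}$ is happy.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction we choose $\bar n^j$ and pairwise disjoint countable sets $\cA_j\subseteq\cA$ such that $n^j_k(A)\to0$ for $A\in\cA\setminus\cA_j$. This suffices, as any finite subset of $\cA$ misses some $\cA_j$.

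By freeness there is a block sequence with $k$-th member in $\Pi_k$ which tends to $0$ on each member of $\bigcup_{i<j}\cA_i$. Its subsequences have the same properties. One of them tends to $0$ on all but countably many members of $\cA$. Otherwise we could choose a $\subseteq^*$-decreasing $\omega_1$-sequence of subsequences and distinct $A_\zeta\in\cA$ such that the measure of $A_\zeta$ has a positive limit along the $\zeta$-th subsequence. By almost disjointness any finitely many of these limits have sum $\le1$, which is impossible.

(2) Choose the $m_k$ in turn, far enough out in the sequences $\bar n^j$, using each $j$ infinitely often.

(3) Partition regularity holds because $I$ is an ideal. For diagonalization apply (2) to $\Pi_n=\{m_k:k\in A_n\}$.
\end{proof}

\begin{proposition}\label{tower}
There are free block sequences $\bar m^\zeta$ $(\zeta<\omega_1)$, each condensing the earlier ones, and a set $S\subseteq\omega_1$ of limit ordinals, satisfying (a)--(d) below. We call the sets $\rho^\zeta_k=\supp m^\zeta_k$ the \emph{$\zeta$-blocks}.
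\begin{enumerate}
\item[(a)] For every bounded $f:\omega\to\mathbb R$, the limit $\mu(f)=\lim_k m^\zeta_k(f)$ exists, with the same value, for all large $\zeta$.
\item[(b)] Let $\zeta<\omega_1$, $\sigma>0$, $\varphi:\omega\times[\omega]^{<\aleph_0}\to[0,1]$, and let $\cY_n$ $(n<\omega)$ be families of finite subsets of $\omega$. For $W\subseteq\omega$ let $\varphi_W$ have the value $\varphi(k,W\cap\rho^\zeta_k)$ on $\rho^\zeta_k$, and $0$ outside the $\zeta$-blocks. Assume that every $W$ with $\mu(\varphi_W)\ge\sigma$ includes a member of each $\cY_n$. Then there are $\eta>\zeta$ and $n_k\ge k$ such that for all $k$ and $W$,
\[
m^\eta_k(\varphi_W)\ge2\sigma\ \Rightarrow\ W\cap\rho^\eta_k\text{ includes a member of }\cY_{n_k}.
\]
\item[(c)] If $\delta\in S$, then $m^\delta_k=\frac12(m^{\delta,0}_k+m^{\delta,1}_k)$, where for each $e$ and $\zeta<\delta$ the sequence $\bar m^{\delta,e}$ condenses $\bar m^\zeta$, and $U_{f_\zeta}(\supp m^{\delta,e}_k)\subseteq X^e_\delta$ for all large $k$.
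\item[(d)] Let $M\prec\cH(\chi)$ be countable and contain $\cA$, $\langle f_\zeta:\zeta<\omega_1\rangle$ and $\langle\bar m^\zeta:\zeta<\omega_1\rangle$. If $\delta=M\cap\omega_1$ and $X_\delta$ block-splits $M$, then $\delta\in S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the point masses; they are free as $\cA$ is infinite. By CH we can treat each $f$ of (a) at some successor stage, and each tuple of (b) at some successor stage above its $\zeta$. Let $\bar m$ be the sequence obtained just before that stage.

For $f$, use partition regularity to find nested intervals $J_n$ with lengths tending to $0$ such that $\{m_k:m_k(f)\in J_n\}$ is free. Then apply \ref{free}(2). The resulting limit is inherited by condensations.

For a tuple from (b), we may assume that every $m_k$ is a convex combination of members of $\bar m^\zeta$. Then $m_k(\varphi_W)$ depends only on $W\cap\supp m_k$. Let $\cF_n$ consist of the finite $a\subseteq\omega$ for which there is $W\subseteq\bigcup_{k\in a}\supp m_k$ that includes no member of $\cY_n$ and has $m_k(\varphi_W)\ge\sigma$ for all $k\in a$.

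\emph{Case 1:} for some $n$ and $A$, $\bar m\rest A$ is free and $[A]^{<\aleph_0}\subseteq\cF_n$. Continue with $\bar m\rest A$. By compactness some $W$ includes no member of $\cY_n$ and has $m_k(\varphi_W)\ge\sigma$ for all $k\in A$. So in the end $\mu(\varphi_W)\ge\sigma$, and the assumption of (b) fails.

\emph{Case 2:} otherwise. By \ref{MP}(1) and \ref{free}(3), for each $n$ there is $A_n$ such that $\bar m\rest A_n$ is free and \ref{MP}(2) applies to $\cF_n$ and every infinite subset of $A_n$. Let $\Pi_n$ consist of the convex combinations $\sum_k\lambda(k)m_k$ with $\lambda(a)<\sigma$ for all $a\in\cF_n$. Applying \ref{MP}(2) to tails of the sets $\{k\in A_n:m_k(B)<\varepsilon\}$, we see that $\Pi_n$ is free. Suppose $m=\sum_k\lambda(k)m_k\in\Pi_n$ and $m(\varphi_W)\ge2\sigma$. The set $\{k\in\supp\lambda:m_k(\varphi_W)\ge\sigma\}$ has $\lambda$-measure $\ge\sigma$, so it is not in $\cF_n$. Hence $W\cap\supp m$ includes a member of $\cY_n$. Continue with the sequence given by \ref{free}(2) for the sets $\bigcup_{n\ge k}\Pi_n$.

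At a limit $\delta$, if there is a free block sequence as in (c), take it and put $\delta$ into $S$. Otherwise let $\zeta_i$ increase to $\delta$, and apply \ref{free}(2) to the sets $\Gamma_i$ of weights which are, for each $i'\le i$, convex combinations of members of $\bar m^{\zeta_{i'}}$.

It remains to check (d). List $\{f_\zeta:\zeta<\delta\}$ as $\langle f^i:i<\omega\rangle$. Let $\Pi_i$ consist of the weights $\frac12(m^0+m^1)$ such that $m^e\in\Gamma_i$ and $U_{f^{i'}}(\supp m^e)\subseteq X^e_\delta$ for both $e$ and all $i'\le i$. By \ref{free}(2) it is enough to show that $\Pi_i$ is free. By \ref{free}(1) and elementarity there are subsequences $\bar n^j\in M$ $(j<\omega)$ of $\bar m^{\zeta_i}$ such that every $B\in I$, whether in $M$ or not, has measure tending to $0$ along one of them. For each $j$ the finite sets $\bigcup_{i'\le i}U_{f^{i'}}(\supp n^j_k)$ form a sequence in $M$ whose minima tend to infinity. Some interval partition in $M$ has one of these sets inside each interval. So each $X_\delta^e$ includes infinitely many of them, and $\Pi_i$ is free.
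\end{proof}

By freeness, $\mu(B)=0$ for every $B\in I$. We next add auxiliary coordinates, to have many measure preserving maps.

\begin{definition}\label{alg}\leavevmode
\begin{enumerate}
\item For $\alpha<\omega_1$ let $\Lambda_\alpha=\omega\times[0,1]^\alpha$. The coordinates in $[0,1]$ are called \emph{labels}. Objects defined on $\Lambda_\alpha$ are also regarded as defined on $\Lambda_\beta$ for $\beta>\alpha$. Weights and $\mu$ are applied to bounded Borel functions on $\Lambda_\alpha$ by first integrating out the labels with Lebesgue measure. A block $\rho$ is identified with $\rho\times[0,1]^\alpha$.
\item $\bB_\alpha$ is the algebra of Borel subsets of $\Lambda_\alpha$ modulo $\mu$-null sets, and $\bB=\bigcup_{\alpha<\omega_1}\bB_\alpha$.
\item A Borel bijection of $\Lambda_\alpha$ is \emph{local} if for some $\zeta$ it preserves every $\rho^\zeta_k$ and every $m^\zeta_k$. The automorphisms of $\bB$ induced by local maps form a group $G$. For $\cC\subseteq\bB$, $\Fix(\cC)$ is the pointwise stabilizer of $\cC$ in $G$. Let $G^\alpha=\Fix(\bB_\alpha)$.
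\item A \emph{cell partition} divides, for some $\zeta$ and $\alpha\ge1$, each $\zeta$-block of $\Lambda_\alpha$ into finitely many Borel \emph{cells} of positive weight. The classes of all unions of cells form a \emph{cell algebra}. The letters $\cS,\cT$ denote cell algebras.
\end{enumerate}
\end{definition}

Finitely many blocks form a null set, and so does the complement of the union of the $\zeta$-blocks. We ignore such sets; thus in (3) and (4) the level $\zeta$ can always be increased.

Given Borel sets $b_0\subseteq b_1\subseteq\cdots$, choose $\eta$ with $m^\eta_k(b_n)\to\mu(b_n)$ for all $n$. If $n(k)\to\infty$ slowly enough, then $\bigcup_k(b_{n(k)}\cap\rho^\eta_k)$ has measure $\lim_n\mu(b_n)$ and almost includes each $b_n$. So $(\bB,\mu)$ is a probability algebra, and in the same way cell algebras are complete subalgebras. Members of $L^\infty(\bB)$ are represented by bounded Borel functions, and $\bE[\,\cdot\,|\,\cS]$ is averaging over cells. There are $\aleph_1$ elements of $\bB$, elements of $G$, and cell algebras.

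\begin{definition}\label{resample}
Let $\cS$ be given by a cell partition of $\Lambda_\alpha$. For each cell $c$ fix a measure preserving Borel isomorphism $\theta_c$ from $[0,1]$ onto $c$ with its normalized measure. Let $\beta\ge\alpha$. For a point whose $\Lambda_\alpha$-part is $x\in c$ and whose $\beta$-th label is $r$, put $y_\beta=\theta_c(r)$. The \emph{resampling map} $h_\beta\in\Fix(\cS)$ is induced by $(x,r)\mapsto(y_\beta,\theta_c^{-1}(x))$.
\end{definition}

Given the cell, $x$ and the points $y_\beta$ are independent and identically distributed, and $h_\beta f=f(y_\beta)$ for functions $f$ on $\Lambda_\alpha$.

\begin{lemma}\label{cells}\leavevmode
\begin{enumerate}
\item If $g\in\Fix(\cS)$, then outside a null set $g$ keeps every point in its cell.
\item Let $\cS\subseteq\cT$. Assign to each $\cT$-cell an $\cS$-cell having the largest intersection with it. Outside a null set, every point lies in the $\cS$-cell assigned to its $\cT$-cell. Hence the common refinement of two cell partitions gives the least cell algebra $\cS\vee\cS'$ including their algebras.
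\item Let $\cC$ be generated by cell algebras $\cS_0\subseteq\cS_1\subseteq\cdots$. For $j<\omega$ let $\cT_j\supseteq\cC$, and let $u_j\in L^\infty(\bB)$ have $\bE[u_j|\cC]=0$. Then there is $\cS\supseteq\cC$ such that $\cS\subseteq\cT_j$ and $\bE[u_j|\cS]=0$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work at a level common to $g$ and the partition. In each block take a random union $U$ of cells. The expected measure of $U\triangle gU$ is half the measure of the set of points that change cell. In each block choose $U$ attaining at least the expectation. The union of these sets is in $\cS$, so it is fixed by $g$.

(2) A resampling map for $\cT$, on a $\Lambda_\alpha$ carrying both partitions, is in $\Fix(\cS)$. Use (1) and the inequality $1-\max_ip_i\le1-\sum_ip_i^2$ for probability vectors.

(3) By (2) we may assume that the partitions for the $\cS_n$ successively refine each other. Let $v_n$ be the sum, over $j\le n$, of the indicator of the exceptional set in (2) for $\cS_n\subseteq\cT_j$ and the absolute value of the $\cS_n$-cell average of $u_j$. Then $\mu(v_n)=0$. Choose $\eta$ above the levels of all the partitions such that $m^\eta_k(v_n)\to0$ for every $n$. Let $n(k)\to\infty$ so slowly that $m^\eta_k(v_{n(k)})\to0$ and, for large $k$, $\rho^\eta_k$ is a union of cells of $\cS_{n(k)}$. Use these cells on $\rho^\eta_k$.
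\end{proof}

\section{Virtual sets}

\begin{discussion}
A condition will have a finite stem and a reservoir $W$ of positive measure. Removing members of $\cA$ from $W$ costs nothing. To protect $X_\delta$, a condition promises that $W$ will always contain many pairs of points, one on each side of $X_\delta$, which a model $N$ of height $\delta$ cannot tell apart. These pairs are sampled from the cells of a suitable partition. Several promises together give a cube of points.

The compactness argument in \S4 produces limits of reservoirs which are not subsets of $\omega$. We therefore admit such limits, as finitely additive measures, into the conditions. The pairs must then be indistinguishable also by the limits which belong to $N$. The main point of this section, Lemma \ref{thin}, is that this can be arranged while the cells stay independent of $X_\delta$.
\end{discussion}

\begin{definition}\leavevmode
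\begin{enumerate}
\item $\bA$ is the free product of $\bB$ and the free Boolean algebra generated by the left cosets of $G^0$ in $G$. The generator $G^0$ is denoted by $\bv$. The group $G$ acts naturally on $\bA$. A \emph{term} is an element $b\wedge g_1\bv\wedge\dots\wedge g_n\bv$ with $b\in\bB$, $n\ge0$.
\item Fix $z\in\cH(\aleph_2)$ coding the objects of \ref{hyp} and \ref{tower}, a partition for each cell algebra, the choices in \ref{resample}, and enumerations in type $\omega_1$ of $\bA$, of $G$ and of the cell algebras. A \emph{model} is a countable $N\prec\cH(\aleph_2)$ with $z\in N$. Its \emph{height} is $\delta_N=N\cap\omega_1$.
\item Let $K$ be a model or $\cH(\aleph_2)$. A \emph{virtual set over $K$} is a $(G\cap K)$-invariant finitely additive probability $\Xi$ on $\bA\cap K$ which agrees with $\mu$ on $\bB\cap K$. For $K=\cH(\aleph_2)$ we just say \emph{virtual set}.
\end{enumerate}
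\end{definition}

Models of equal height contain the same elements of $\bA$, the same elements of $G$ and the same cell algebras. An isomorphism between them which fixes $z$ fixes all these objects. Each element of $\bA$ is fixed by some $G^\alpha$, so each element of $\bA\cap N$ is fixed by $G^{\delta_N}$.

A virtual set $\Xi$ gives a probability algebra extending $\bB$, with an action of $G$. Write $\Xi[t]=\bE[t|\bB]$, computed there. For virtual sets $\Xi,\Xi'$, form the relatively independent product of their algebras over $\bB$, and interpret $g\bv$ as the intersection of its two copies. This defines a virtual set $\Xi\wedge\Xi'$ with
\[
(\Xi\wedge\Xi')[t]=\Xi[t]\cdot\Xi'[t]\quad\text{for every term }t.
\]
Write $\Xi'\ll\Xi$ if every $\Xi$-null term is $\Xi'$-null. Thus $\Xi\wedge\Xi'\ll\Xi,\Xi'$. For $W\subseteq\omega$, substituting $gW$ for $g\bv$ gives a homomorphism $a\mapsto a(W)$ from $\bA$ to $\bB$, and a virtual set $\Xi_W(a)=\mu(a(W))$.

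If $\Xi$ is a virtual set over $K$ and $\cS\in K$, let $E_\cS$ be the orthogonal projection of $L^2(\Xi)$ onto the vectors fixed by $\Fix(\cS)\cap K$. It is the conditional expectation onto the algebra $\cI_\cS$ of invariant elements.

\begin{lemma}\label{proj}
Let $\Xi$ be a virtual set over $K$, and let $\cS,\alpha,\beta\in K$ be as in \ref{resample}. If $u,u'\in L^2(\Xi)$ are fixed by $G^\alpha\cap K$, then
\[
\langle u',h_\beta u\rangle=\langle E_\cS u',E_\cS u\rangle .
\]
\end{lemma}

\begin{proof}
If two elements of $G\cap K$ agree on $\bB_\alpha$, they agree on $u$. Applying the transposition of two labels, we see that $\langle u',h_\beta u\rangle$ does not depend on $\beta$. Let $g\in\Fix(\cS)\cap K$. For large $\beta\in K$, $g$ does not change the $\beta$-th label, so by \ref{cells}(1) it does not change $y_\beta$. Hence $gh_\beta u=h_\beta u$. So a weak cluster point of $h_\beta u$, as $\beta$ increases in $K\cap\omega_1$, is fixed by $\Fix(\cS)\cap K$. It has the same projection as $u$, so it equals $E_\cS u$.
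\end{proof}

In particular, in any probability algebra with a $G$-action extending that on $\bB$, the projection onto the $\Fix(\cS)$-invariant vectors agrees on $L^2(\bB)$ with $\bE[\,\cdot\,|\cS]$.

\begin{definition}
Let $\Xi$ be a virtual set and $t$ a term. We say that $\cS$ \emph{absorbs} $(\Xi,t)$ if in $L^2(\Xi)$ the vector $t-E_\cS t$ is orthogonal to $uw$ for all $u\in L^\infty(\bB)$ and $w\in L^\infty(\cI_\cS)$.
\end{definition}

\begin{lemma}\label{absorb}
Let $\cS$ absorb $(\Xi,t)$, let $\alpha,\beta$ be as in \ref{resample}, and let $t$ be fixed by $G^\alpha$. Then $\Xi[t\wedge h_\beta t]\ge\Xi[t]^2$.
\end{lemma}

\begin{proof}
Put $w=E_\cS t$ and $v=t-w$. Both are fixed by $G^\alpha$, and $|v|\le1$. We first show that $F=\bE[v\cdot h_\beta v|\bB]$ vanishes.

The function $F$ is invariant under all permutations of countably many labels outside $\alpha\cup\{\beta\}$. So it is represented by a Borel function $F(x,y_\beta)$ of two points of a cell. By transposing labels, the same function works for every $\beta\ge\alpha$. Let $v_\beta=F(x,y_\beta)\cdot h_\beta v$, so that $\langle v,v_\beta\rangle=\|F\|_2^2$. For $\beta\ne\beta'$ we have $h_\beta h_{\beta'}v=h_{\beta'}v$, hence $\bE[h_\beta v\cdot h_{\beta'}v|\bB]=F(y_\beta,y_{\beta'})$. Average $v_\beta$ over more and more $\beta$ and use the Cauchy--Schwarz inequality to get
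\[
\|F\|_2^4\le\langle v_\beta,v_{\beta'}\rangle
=\mu\big(F(x,y_\beta)F(x,y_{\beta'})F(y_\beta,y_{\beta'})\big).
\]
In each cell $c$ choose a value $x_c$ of $x$ at which the integral over $y_\beta,y_{\beta'}$ is at least its average. Let $u(y)=F(x_c,y)$ for $y\in c$. By Lemma \ref{proj} and absorption,
\[
\|F\|_2^4\le\mu\big(u(x)u(y_\beta)F(x,y_\beta)\big)
=\langle uv,h_\beta(uv)\rangle=\|E_\cS(uv)\|_2^2=0 .
\]
Absorption also gives $\bE[v|\bB]=\bE[vw|\bB]=0$. Since $h_\beta w=w$,
\[
\Xi[t\wedge h_\beta t]=\bE[w^2|\bB]\ge\bE[w|\bB]^2=\Xi[t]^2.\qedhere
\]
\end{proof}

\begin{definition}
A \emph{filter} is a nonempty family $\fF$ of cell algebras, closed upward under inclusion, in which any countably many members include a common member. Its \emph{tail} is the algebra $\bigcap\fF$. It is \emph{small} if the tail is separable. It is \emph{thin} if $\fF\cap\fG$ is small for every small filter $\fG$.
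\end{definition}

We say that something holds for \emph{all coarse} $\cS\in\fF$ if it holds for all members of $\fF$ included in some fixed member. A decreasing net of projections converges strongly, and $\fF$ is countably directed. So for each $u\in L^2(\bB)$ we have $\bE[u|\cS]=\bE[u|\bigcap\fF]$ for all coarse $\cS\in\fF$. To show that the tail is included in an algebra $\bD$, it is enough to find for each bounded $u$ with $\bE[u|\bD]=0$ some $\cS\in\fF$ with $\bE[u|\cS]=0$.

\begin{lemma}\label{thin}\leavevmode
\begin{enumerate}
\item The intersection of countably many filters is a filter. If they form a decreasing sequence, its tail is generated by their tails.
\item The filter of all cell algebras is thin. Thin filters are small. The class of thin filters is closed under the action of $G$ and under countable intersections.
\item For every virtual set $\Xi$ and term $t$ there is a thin filter $\fF_0$ such that, for every thin $\fF\subseteq\fF_0$, all coarse $\cS\in\fF$ absorb $(\Xi,t)$.
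\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first statement follows from \ref{cells}(2),(3). Let $\fF_0\supseteq\fF_1\supseteq\cdots$, let $\bD$ be generated by the tails, and let $u$ be bounded with $\bE[u|\bD]=0$. Choose $\cT_n\in\fF_n$ with $\bE[u|\cT_n]=0$. Then choose $\cS_n\in\fF_n$ included in every $\cT_k$ with $k\ge n$. Now $\cS_0\vee\dots\vee\cS_n\subseteq\cT_n$. So \ref{cells}(3) gives $\cS$ including all the $\cS_n$ with $\bE[u|\cS]=0$, and $\cS\in\bigcap_n\fF_n$.

(2) The partition into $\eta$-blocks, for large $\eta$, shows that all cell algebras form a filter with trivial tail. The rest follows from the definitions and (1).

(3) Work in $L^2(\Xi)$. Let $\cS^+$ be the subalgebra of $\bB$ generated by $\cS$ and the functions $\bE[tw|\bB]$ for $w\in L^\infty(\cI_\cS)$. It increases with $\cS$.

We check that $\cS^+$ is countably generated over $\cS$. The conditional expectation of $t$ on the algebra generated by $\bB\cup\cI_\cS$ is measurable over $\bD\cup\cI_\cS$ for some countable Boolean algebra $\bD\subseteq\bB$. For $w\in L^\infty(\cI_\cS)$ the function $\bE[w|\bB]$ is $\cS$-measurable. So $\cS^+$ is included in the algebra generated by $\bD\cup\cS$. It is therefore generated by $\cS$ and the functions $\bE[d|\cS^+]$, $d\in\bD$.

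By \ref{cells}(3), for every filter $\fF$ the family
\[
\fF^+=\{\cT:\cT\supseteq\cS^+\text{ for some }\cS\in\fF\}\subseteq\fF
\]
is a filter. We claim:
\begin{enumerate}
\item[$(*)$] if $\fF$ is small, then so is $\fF^+$.
\end{enumerate}
For $k\ge1$ consider the relatively independent product over $\bB$ of $k$ copies of the algebra of $\Xi$, with the diagonal action of $G$. Let $t_k$ be the intersection of the $k$ copies of $t$. Let $\cI^k_\cS$ be the algebra of $\Fix(\cS)$-invariant elements, and $\cI^k=\bigcap_{\cS\in\fF}\cI^k_\cS$. On $L^2(\bB)$, conditional expectation on $\cI^k$ is conditional expectation on the tail of $\fF$. Choose a separable $\bD\subseteq\bB$ including the tail such that, for every $k$, the conditional expectation of $t_k$ on the algebra generated by $\bB\cup\cI^k$ is measurable over $\bD\cup\cI^k$.

Let $u\in L^\infty(\bB)$ and $\bE[u|\bD]=0$. Then $\bE[ud|\cI^k]=0$ for all $d\in\bD$, and so $\bE[ut_k|\cI^k]=0$. By countable directedness there is $\cS\in\fF$ such that $\bE[u|\cS]=0$ and $\bE[ut_k|\cI^k_\cS]=0$ for all $k$. Thus
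\[
\mu\Big(u\cdot b\cdot\prod_{i<k}\bE[tw_i|\bB]\Big)=0
\qquad(k\ge0,\ b\in\cS,\ w_i\in L^\infty(\cI_\cS)),
\]
that is, $\bE[u|\cS^+]=0$. By \ref{cells}(3), $\bE[u|\cT]=0$ for some $\cT\in\fF^+$. So the tail of $\fF^+$ is included in $\bD$, proving $(*)$.

Since $(\fF\cap\fG)^+\subseteq\fF^+\cap\fG$, it follows that $\fF^+$ is thin whenever $\fF$ is.

Let $\epsilon(\fF)=\min\{\|E_\cS t\|_2:\cS\in\fF\}$. This number can only grow when $\fF$ shrinks. By (2) its supremum over the thin filters is attained, say by $\fF_0$. Let $\fF\subseteq\fF_0$ be thin. Then $\epsilon(\fF^+)=\epsilon(\fF)$. Choose $\cS_0\in\fF$ and $\cT\supseteq\cS_0^+$ with $\|E_\cT t\|_2=\epsilon(\fF)$. For $\cS\subseteq\cS_0$ in $\fF$ we have $\cS\subseteq\cS^+\subseteq\cT$, and comparing norms gives $E_\cS t=E_\cT t$. Let $u\in L^\infty(\bB)$, $w\in L^\infty(\cI_\cS)$ and $u'=\bE[u|\cS^+]$. Then
\[
\langle t,uw\rangle=\langle t,u'w\rangle=\langle E_\cT t,u'w\rangle
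=\langle E_\cS t,u'w\rangle=\langle E_\cS t,uw\rangle .
\]
The first equality holds by the definition of $\cS^+$, the second because $u'w$ is $\cI_\cT$-measurable, and the last because $E_\cS u'=E_\cS u$. So $\cS$ absorbs $(\Xi,t)$.
\end{proof}

\begin{definition}
Let $N$ be a model of height $\delta\in S$.
\begin{enumerate}
\item $\fE(N)$ is the set of $\cS$ which belong to every thin filter in $N$, absorb every pair $(\Xi,t)\in N$, and satisfy $\bE[X_\delta|\cS]=1/2$.
\item For a cell algebra $\cS$ let $\alpha\ge\delta$ be least such that $\Lambda_\alpha$ carries the chosen partition for $\cS$, and let $h=h_\alpha$ be the corresponding resampling map. For a term $t$ put
\[
\tau_{\delta,\cS}(t)=(t\wedge X^0_\delta)\wedge h(t\wedge X^1_\delta).
\]
\end{enumerate}
\end{definition}

The operation $\tau_{\delta,\cS}$ commutes with meets, maps terms to terms, and maps $\bB$ into $\bB$. All filters and virtual sets lie in $\cH(\aleph_2)$, so the relation $\cS\in\fE(N)$ is definable there from $z$.

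\begin{claim}\label{E}
Let $N$ be a model of height $\delta\in S$.
\begin{enumerate}
\item $\fE(N)\neq\emptyset$, and each of its members includes $\bB\cap N$.
\item $G\cap N$ fixes $X_\delta$ and maps $\fE(N)$ to itself.
\item If $L$ is a finite nonempty set of models of height $\delta$, then any two members of $\bigcap_{N'\in L}\fE(N')$ include a third.
\end{enumerate}
\end{claim}

\begin{proof}
(1) Let $\fF_N$ be the intersection of the thin filters in $N$. It is thin, and by \ref{thin}(1) its tail lies in the closure of $\bB\cap N$. For $b\in\bB\cap N$ there is $\zeta<\delta$ with $m^\zeta_k(b)\to\mu(b)$. So \ref{tower}(c) gives $\mu(b\wedge X_\delta)=\mu(b)/2$. By this and \ref{thin}(3), all coarse members of $\fF_N$ are in $\fE(N)$. Finally, absorption of the term $b$ implies $b=\bE[b|\cS]$.

(2) A member of $G\cap N$ preserves the $\zeta$-blocks for some $\zeta<\delta$. Almost every $\delta$-block is a union of $\zeta$-blocks on which $X_\delta$ is constant. This gives the first statement. The second follows, as $G\cap N$ permutes the thin filters and the terms of $N$.

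(3) The filter $\bigcap_{N'\in L}\fF_{N'}$ is thin and contains the two given algebras. By \ref{thin}(3) it has a member included in both which absorbs all the required pairs. Independence from $X_\delta$ passes to subalgebras.
\end{proof}

The next lemma compresses a promise made at height $\delta$ into a virtual set over $N$.

\begin{lemma}\label{transfer}
Let $N\in K$, where $N$ is a model of height $\delta\in S$, and let $\Xi$ be a virtual set over $K$. Let $\fE\subseteq\fE(N)\cap K$ be nonempty, downward directed and $(G\cap N)$-invariant. There is a virtual set $\Xi^-$ over $N$ such that for every term $t\in N$:
\begin{enumerate}
\item $\Xi^-(t)>0$ iff $\Xi(\tau_{\delta,\cS}(t))>0$ for some $\cS\in\fE$;
\item $\Xi^-(t)\le2\,\Xi(t\wedge X^e_\delta)$ for both $e$, hence $\Xi^-(t)\le\Xi(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the strong limit of $E_\cS$ along $\fE$. It is a conditional expectation. It commutes with $G\cap N$, because $gE_\cS g^{-1}=E_{g\cS}$. It fixes $\bB\cap N$, and $EX^e_\delta=1/2$ by Lemma \ref{proj}. So
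\[
\lambda(a\otimes a')=4\langle E(aX^0_\delta),E(a'X^1_\delta)\rangle
\]
defines a finitely additive probability on the free product of two copies of $\bA\cap N$, invariant under the diagonal action of $G\cap N$. Pull it back along the homomorphism given by $b\mapsto b\otimes1$ and $g\bv\mapsto g\bv\otimes g\bv$. The result is a virtual set $\Xi^-$ over $N$.

For a term $t\in N$ put $u_e=tX^e_\delta$. Then
\[
\Xi^-(t)=4\langle Eu_0,Eu_1\rangle,\qquad
\Xi(\tau_{\delta,\cS}(t))=\langle E_\cS u_0,E_\cS u_1\rangle,
\]
the latter by Lemma \ref{proj}. Clause (2) follows from $Eu_{1-e}\le1/2$. The forward direction of (1) follows from strong convergence. Conversely, if $v=\min(E_\cS u_0,E_\cS u_1)\ne0$, then $Eu_0,Eu_1\ge Ev\ne0$.
\end{proof}

\section{The forcing}

A finite set $\cN$ of models is a \emph{symmetric system} if for all $N,N'\in\cN$:
\begin{itemize}
\item if $\delta_N=\delta_{N'}$, there is an isomorphism $\Psi_{N,N'}:(N,\in,z)\to(N',\in,z)$ which is the identity on $N\cap N'$ and maps $\cN\cap N$ into $\cN$;
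\item if $\delta_N<\delta_{N'}$, then $N$ belongs to some member of $\cN$ of height $\delta_{N'}$.
\end{itemize}

\begin{fact}[{\cite{AM15a,AM15b}}]\label{sym}
Let $\cN$ be a symmetric system and $N\in\cN$. Then $\cN\cap N$ is a symmetric system. If $\cM\in N$ is a symmetric system including $\cN\cap N$, then
\[
\cN+\cM=\cN\cup\{\Psi_{N,N'}(K):K\in\cM,\ N'\in\cN,\ \delta_{N'}=\delta_N\}
\]
is a symmetric system.
\end{fact}

Note that the members of $\cN+\cM$ of height below $\delta_N$ are exactly the displayed copies of members of $\cM$.

\begin{definition}
Let $\cN$ be a symmetric system with heights $\delta_1<\dots<\delta_m$, and let $c\subseteq S\cap\{\delta_1,\dots,\delta_m\}$. A \emph{route from $\delta_j$} for $(\cN,c)$ is a composition $T=\tau_m\circ\dots\circ\tau_j$ where:
\begin{itemize}
\item if $\delta_i\notin c$, then $\tau_i$ is the identity;
\item if $\delta_i\in c$, then $\tau_i=\tau_{\delta_i,\cS_i}$, where $\cS_i\in\fE(N)$ for all $N\in\cN$ of height $\delta_i$ and, if $i<m$, $\cS_i$ belongs to the models of height $\delta_{i+1}$.
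\end{itemize}
An \emph{$(\cN,c)$-cube} is a term $T(\bv)$ with $T$ a route from $\delta_1$. If $\cN=\emptyset$, the only cube is $\bv$.
\end{definition}

\begin{definition}
A condition of $Q$ is a tuple $q=(s,W,\Xi,\cN,c)$ such that:
\begin{enumerate}
\item[(a)] $s\subseteq\omega$ is finite, and $W\subseteq\omega$ lies above $s$;
\item[(b)] $\Xi$ is a virtual set and $\Xi(\bv\setminus W)=0$;
\item[(c)] $\cN,c$ are as above, and $\Xi(t)>0$ for some $(\cN,c)$-cube $t$.
\end{enumerate}
A condition $(s',W',\Xi',\cN',c')$ extends $q$ if
\[
s\subseteq s'\subseteq s\cup W,\quad W'\subseteq W,\quad \Xi'\ll\Xi,\quad \cN'\supseteq\cN,\quad c'\supseteq c .
\]
The union of the stems $s$ in the generic filter is denoted by $\dot Z$.
\end{definition}

The cube in (c) is not part of the condition, and an extension may use a different one.

\begin{claim}\label{tools}
Let $(s,W,\Xi,\cN,c)\in Q$, and let $N\in\cN$ have height $\delta$.
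\begin{enumerate}
\item There is a virtual set $\tilde\Xi$ over $N$ such that for all terms $t\in N$:
\begin{itemize}
\item $\tilde\Xi(t)>0$ iff $\Xi(T(t))>0$ for some route $T$ from $\delta$;
\item $\tilde\Xi(t)\le\mu(t(W))$;
\item if $\delta\in c$, then $\tilde\Xi(t)\le2\mu(t(W)\wedge X^e_\delta)$ for both $e$.
\end{itemize}
\item Let $\Xi'\in N$ be a virtual set, $t\in N$ a term, and $b\in\bB$ the support of $\Xi'[t]$. If $T$ is a route from $\delta$ and $\Xi(T(t\wedge b))>0$, then $(\Xi\wedge\Xi')(T(t))>0$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\delta=\delta_j$. Choose $N=N_j\in N_{j+1}\in\dots\in N_m$ in $\cN$ with $N_i$ of height $\delta_i$, and let $N_{m+1}=\cH(\aleph_2)$.

(1) Starting from $\Xi$, pass from a virtual set over $N_{i+1}$ to one over $N_i$, for $i=m,\dots,j$. If $\delta_i\notin c$, restrict. If $\delta_i\in c$, apply Lemma \ref{transfer} to the set $\fE_i$ of algebras allowed as $\cS_i$ in a route. This set is nonempty by clause (c). By symmetry, and as the isomorphisms fix cell algebras,
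\[
\fE_i=N_{i+1}\cap\bigcap\{\fE(N'):N'\in\cN\cap N_{i+1},\ \delta_{N'}=\delta_i\}.
\]
So it is directed and invariant by \ref{E} and elementarity. The inequalities follow from \ref{transfer}(2), since $t\le t(W)$ modulo $\Xi$ by (b) and invariance.

(2) Suppose $\delta_i\in c$, $t'\in N_i$ is a term, and $\Xi'[t']>0$ on $b'\in\bB$. By Lemma \ref{absorb},
\[
\Xi'[\tau_i(t')]\ge X^0_{\delta_i}\cdot hX^1_{\delta_i}\cdot\Xi'[t']^2 ,
\]
which is positive on $\tau_i(b')$. Also $\tau_i(t')\in N_{i+1}$. By induction $\Xi'[T(t)]>0$ on $T(b)$. The assumption says that $\Xi[T(t)]$ has positive integral over $T(b)$. So the product of these two functions has positive integral.
\end{proof}

\begin{claim}\label{easy}\leavevmode
\begin{enumerate}
\item $\dot Z$ is forced to be infinite and almost disjoint from every member of $\cA$.
\item Let $N$ be a model and $p=(s,W,\Xi,\cN,c)\in Q\cap N$. Adding $N$ to $\cN$ gives a condition. If $\delta_N\in S$, we may also add $\delta_N$ to $c$.
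\end{enumerate}
\end{claim}

\begin{proof}
(1) Every cube is $\le\bv$, so $\mu(W)>0$ and $W$ is infinite. We can remove any null set from $W$, in particular any member of $I$. So we can also move any element of $W$ into the stem.

(2) By elementarity there is a route in $N$ whose cube $t$ has $\Xi(t)>0$. This gives the first statement. If $\delta=\delta_N\in S$, take $\cS\in\fE(N)$. The function $\Xi[t]$ is in $N$, hence $\cS$-measurable. Lemma \ref{absorb} gives $\Xi(\tau_{\delta,\cS}(t))\ge\frac14\mu(\Xi[t]^2)>0$.
\end{proof}

The following lemma yields both properness and the preservation of $X_\delta$.

\begin{lemma}\label{key}
Let $M\prec\cH(\chi)$ be countable with $z\in M$, and let $N=M\cap\cH(\aleph_2)$ and $\delta=\delta_N$. Let $\langle D_n,\ell_n:n<\omega\rangle\in M$, where $D_n\subseteq Q$ is dense and $\ell_n:D_n\to\omega$. Let $q=(s,W,\Xi,\cN,c)\in Q$ with $N\in\cN$, and let $e<2$.

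Then for arbitrarily large $n$ there is $p\in D_n\cap M$ which is compatible with $q$ and, in case $\delta\in c$, satisfies $[n,\ell_n(p))\subseteq X^e_\delta$.
\end{lemma}

\begin{proof}
Let $\tilde\Xi$ be as in \ref{tools}(1). Write a cube witnessing (c) for $q$ as $T(t^*)$, where $T$ is a route from $\delta$ and $t^*\in N$ is an $(\cN\cap N,c\cap\delta)$-cube. Then $\tilde\Xi(t^*)>0$.

\smallskip
\emph{Step 1: a compact set in $M$.}
The measure $b\mapsto\tilde\Xi(t^*\wedge b)$ is bounded by $\mu$, so it has a density $d\le1$ on the closure of $\bB\cap N$. Choose positive rationals $\gamma,\sigma,\varepsilon$ with
\[
a=\mu(d\ge\gamma)>0,\qquad\sigma<\gamma a/8,\qquad\varepsilon<\gamma\sigma .
\]
Choose $b^*\in\bB\cap N$ at distance less than $\varepsilon$ from $\{d\ge\gamma\}$. Then
\begin{gather}
\tilde\Xi(t^*\wedge b)\ge\gamma\mu(b)-\varepsilon\quad\text{for all }b\le b^*\text{ in }\bB\cap N,\label{e1}\\
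\tilde\Xi(t^*\wedge b^*)\ge\gamma(a-\varepsilon)>4\sigma.\label{e2}
\end{gather}
Let $\cK$ be the set of virtual sets $\Xi'$ such that $\Xi'(t^*\wedge b)\ge\gamma\mu(b)-\varepsilon$ for all $b\le b^*$ in $\bB$. It is a compact subset of $[0,1]^{\bA}$, and $\cK\in M$.

In $M$ fix representatives for $b^*$ and for the sets and maps occurring in $t^*$, all the maps being local at one level $\zeta$. For $W'\subseteq\omega$, the part of $t^*(W')\wedge b^*$ in $\rho^\zeta_k$ depends only on $W'\cap\rho^\zeta_k$. Let $\varphi(k,W'\cap\rho^\zeta_k)$ be its $m^\zeta_k$-measure. So $\varphi\in M$, and in the notation of \ref{tower}(b),
\[
\mu(\varphi_{W'})=\mu(t^*(W')\wedge b^*).
\]

\emph{Step 2: sufficient finite sets.}
Let $Y\subseteq\omega$ be finite. Call $Y$ \emph{$(n,l)$-sufficient} if there are finitely many $p_i=(s_i,W_i,\Xi_i,\cN_i,c_i)\in D_n$ and $(\cN_i,c_i)$-cubes $t_i$ such that, with $b_i$ the support of $\Xi_i[t_i]$:
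\begin{enumerate}
\item[(i)] $s\subseteq s_i\subseteq s\cup Y$, $\cN_i\supseteq\cN\cap N$, $c_i\supseteq c\cap\delta$ and $\ell_n(p_i)\le l$;
\item[(ii)] for every $\Xi'\in\cK$ there is $i$ with $\Xi'(t_i\wedge b_i)>0$.
\end{enumerate}
This notion is definable in $M$. Let $\cY_n$ be the family of sets which are $(n,l)$-sufficient for some $l$.

We check the assumption of \ref{tower}(b). Let $\mu(\varphi_{W'})\ge\sigma$ and $n<\omega$; we may assume that $W'$ lies above $s$. For $\Xi'\in\cK$,
\[
(\Xi'\wedge\Xi_{W'})(t^*)\ge\Xi'(t^*\wedge t^*(W')\wedge b^*)\ge\gamma\sigma-\varepsilon>0 .
\]
So $(s,W',\Xi'\wedge\Xi_{W'},\cN\cap N,c\cap\delta)$ is a condition. Extend it to a member of $D_n$, with virtual set $\Xi''$ and a cube $t$ such that $\Xi''(t)>0$. Let $b$ be the support of $\Xi''[t]$. Then $\Xi''(t\wedge b)>0$ and $\Xi''\ll\Xi'$, so $\Xi'(t\wedge b)>0$. The last inequality is an open condition on $\Xi'$. By compactness of $\cK$, finitely many such extensions give (ii). So $W'$ includes a member of $\cY_n$.

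Let $\eta$ and $\langle n_k:k<\omega\rangle$ in $M$ be given by \ref{tower}(b). In $M$ choose $l_k$ such that every subset of $\rho^\eta_k$ belonging to $\cY_{n_k}$ is $(n_k,l_k)$-sufficient. Choose a strictly increasing $f\in M$ with $f(k)\ge\max(l_k,\min\rho^\eta_k)$. Since $n_k\ge k$ and $\max\rho^\eta_k\ge k$, we have $[n_k,l_k)\subseteq U_f(\rho^\eta_k)$.

\smallskip
\emph{Step 3: choosing a block.}
We find arbitrarily large $k$ such that $m^\eta_k(\varphi_W)\ge2\sigma$ and, if $\delta\in c$, also $[n_k,l_k)\subseteq X^e_\delta$. By \eqref{e2} and \ref{tools}(1), $\mu(\varphi_W)>4\sigma$. This settles the case $\delta\notin c$.

If $\delta\in c$, the same facts give $\mu(t^*(W)\wedge b^*\wedge X^e_\delta)>2\sigma$. By \ref{tower}(c), $m^{\delta,e}_j(\varphi_W)\ge2\sigma$ for infinitely many $j$. For large such $j$, the weight $m^{\delta,e}_j$ is a convex combination of weights $m^\eta_k$, and one of them has $m^\eta_k(\varphi_W)\ge2\sigma$. As $f\in\{f_{\zeta'}:\zeta'<\delta\}$, for large $j$ we also have
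\[
[n_k,l_k)\subseteq U_f(\rho^\eta_k)\subseteq U_f(\supp m^{\delta,e}_j)\subseteq X^e_\delta .
\]

\emph{Step 4: amalgamation.}
Fix such $k$. Some $Y\subseteq W\cap\rho^\eta_k$ is $(n_k,l_k)$-sufficient. As $Y$ is finite, we can take the witnesses $p_i,t_i,b_i$, and routes for the $t_i$, in $M$.

We claim that $\tilde\Xi(t_i\wedge b_i)>0$ for some $i$. Consider the following requirements on a function $\Xi':\bA\to[0,1]$: all instances of additivity, of invariance and of agreement with $\mu$, the inequalities defining $\cK$, and $\Xi'(t_i\wedge b_i)=0$ for every $i$. Each is a closed condition on finitely many values, and the set of requirements is in $M$. If the claim failed, then by \eqref{e1} $\tilde\Xi$ would satisfy every requirement lying in $M$. By elementarity every finite set of requirements would be satisfiable. By compactness so would the whole set, contradicting (ii).

Fix such $i$. By \ref{tools}(1) there is a route $T'$ from $\delta$ with $\Xi(T'(t_i\wedge b_i))>0$. By \ref{tools}(2), $(\Xi\wedge\Xi_i)(T'(t_i))>0$. The cell algebras in the route for $t_i$ are in $N$ and are fixed by the maps $\Psi_{N,N'}$. So they are allowed for the copies of the members of $\cN_i$ as well, and $T'(t_i)$ is an $(\cN+\cN_i,c\cup c_i)$-cube. Therefore
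\[
(s_i,\ W\cap W_i,\ \Xi\wedge\Xi_i,\ \cN+\cN_i,\ c\cup c_i)
\]
is a condition. It extends $p_i$, and it extends $q$ because $s_i\setminus s\subseteq Y\subseteq W$. So $n=n_k$ and $p=p_i$ are as required.
\end{proof}

To get the $\aleph_2$-p.i.c.\ of \cite[VIII, \S2]{Sh98} it is enough to verify the following, where $<^*$ well orders $\cH(\chi)$:
\begin{enumerate}
\item[$(\dagger)$] Let $M,M'\prec(\cH(\chi),\in,<^*)$ be countable and contain $Q$. Let $\Psi:M\to M'$ be an isomorphism which is the identity on $M\cap M'$, and let $p\in Q\cap M$. Then some condition generic for both $M$ and $M'$ extends $p$ and $\Psi(p)$, and forces $r\in\dot G_Q\Leftrightarrow\Psi(r)\in\dot G_Q$ for all $r\in Q\cap M$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{step}]
Clause (A) is \ref{easy}(1). An elementary submodel containing $Q$ (and $\bar X$) contains a parameter $z$ from which $Q$ is defined as above (using $\bar X$). So we may assume that $z$ belongs to the models considered; in $(\dagger)$ take the $<^*$-least such $z$.

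Let $M$ be countable and $N=M\cap\cH(\aleph_2)$. Lemma \ref{key}, applied to constant sequences $D_n=D$, shows that every condition with $N\in\cN$ is $(M,Q)$-generic. By \ref{easy}(2), $Q$ is proper.

For (C), note that $\delta\in S$ by \ref{tower}(d). By \ref{easy}(2) extend $p$ to a condition $q$ with $N\in\cN$ and $\delta\in c$. Given a name in $M$ for an interval partition, let $D_n$ consist of the conditions which for some $l$ force that $[n,l)$ includes one of its intervals. Let $\ell_n$ give the least such $l$. Apply Lemma \ref{key} to arbitrary extensions of $q$ and to both values of $e$. It shows that $q$ forces $X_\delta$ to block-split the partition.

Finally we prove $(\dagger)$. Let $N'=M'\cap\cH(\aleph_2)$. Replace the system $\cN_p$ of $p$ by $\{N,N'\}+\cN_p$. As in Step 4, a cube witnessing (c) whose route lies in $N$ is still a cube. So we get a condition $q_0$, generic for both models.

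Suppose that $q=(s,W,\Xi,\cN,c)$ extends both $q_0$ and some $r\in Q\cap M$ with virtual set $\Xi_r$. We show that $q$ is compatible with $\Psi(r)$. The conditions $r$ and $\Psi(r)$ have the same stem, reservoir and last coordinate. The models of $\Psi(r)$ are in $\cN$ by symmetry. Let $T(t^*)$ witness (c) for $q$, with $t^*\in N$ and $T$ a route from $\delta_N$. Let $b$ be the support of $\Xi_r[t^*]$. As $\Psi$ fixes $t^*$ and $b$, this is also the support of $\Psi(\Xi_r)[t^*]$. Since $\Xi\ll\Xi_r$, we have $\Xi(t^*\setminus b)=0$. By invariance $\Xi(T(t^*\wedge b))=\Xi(T(t^*))>0$. By \ref{tools}(2) for $N'$, replacing $\Xi$ by $\Xi\wedge\Psi(\Xi_r)$ in $q$ gives a condition. It extends $q$ and $\Psi(r)$.

The same argument works with $M$ and $M'$ exchanged. So $q_0$ forces the required equivalence, and it has an extension which also extends $\Psi(p)$.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{main}}

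Assume $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$. List the interval partitions in order type $\omega_1$, and choose $X_\delta$ block-splitting the first $\delta$ of them. Then $X_{M\cap\omega_1}$ block-splits every countable $M\prec\cH(\chi)$ which contains the list.

Let $\langle P_\alpha,\dot Q_\beta:\alpha\le\omega_2,\ \beta<\omega_2\rangle$ be a countable support iteration in which $\dot Q_\beta$ is given by Theorem \ref{step} for $\bar X$ and an infinite almost disjoint family $\dot\cA_\beta$. We use the following theorem of Shelah \cite[VIII, \S2]{Sh98}; see also \cite{Ab10}. Under CH, a countable support iteration of length $\le\omega_2$ of proper $\aleph_2$-p.i.c.\ forcing notions satisfies the $\aleph_2$-c.c., and it preserves CH if its length is $<\omega_2$.

So Theorem \ref{step} applies at every stage. By induction each $P_\alpha$ has a dense subset of size at most $\aleph_2$ and forces $2^{\aleph_1}=\aleph_2$. Each family of $\aleph_1$ reals of the final model appears at an intermediate stage. By the usual bookkeeping we arrange that every infinite almost disjoint family of size $\le\aleph_1$ of the final model is some $\cA_\beta$. By \ref{step}(A), $P_{\omega_2}$ forces $\Ga=2^{\aleph_0}=\aleph_2$.

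It remains to preserve $\bar X$. This is a standard addition to the proof that properness is preserved (see \cite{Ab10}), which we include since \ref{step}(C) concerns only one set for each model.

\begin{lemma}\label{iter}
Let $M\prec\cH(\chi)$ be countable and contain the iteration and $\bar X$, and let $X=X_{M\cap\omega_1}$. Call $q\in P_\alpha$ \emph{good} if it is $(M,P_\alpha)$-generic and forces that $X$ block-splits $M[\dot G_\alpha]$. Suppose $\alpha\le\beta\le\omega_2$ are in $M$, $q\in P_\alpha$ is good, and
\[
q\Vdash\dot p\in P_\beta\cap M\ \text{ and }\ \dot p\rest\alpha\in\dot G_\alpha .
\]
Then there is a good $q'\in P_\beta$ with $q'\rest\alpha=q$ which forces $\dot p\in\dot G_\beta$.
\end{lemma}

\begin{proof}
By induction on $\beta$. For $\beta=\beta'+1$, use the induction hypothesis up to $\beta'$. Then apply \ref{step}(C) to $M[G_{\beta'}]$, which has the same countable ordinals as $M$.

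Let $\beta>\alpha$ be a limit ordinal, and let $\alpha=\alpha_0<\alpha_1<\cdots$ be cofinal in $M\cap\beta$. List the dense open subsets of $P_\beta$ in $M$ as $D_n$. List the $P_\beta$-names in $M$ for interval partitions as $\dot\Pi_n$, each appearing infinitely often. We construct good $q_n\in P_{\alpha_n}$ and $P_{\alpha_n}$-names $\dot p_n$ such that $q_{n+1}\rest\alpha_n=q_n$, and $q_n$ forces $\dot p_n\in P_\beta\cap M$ and $\dot p_n\rest\alpha_n\in\dot G_{\alpha_n}$. Start with $q$ and $\dot p$.

Given $q_n\in G_{\alpha_n}$, choose in $M[G_{\alpha_n}]$ a sequence of successive extensions of $p_n$ which lie in $D_n$, have their restrictions to $\alpha_n$ in $G_{\alpha_n}$, and decide more and more of $\dot\Pi_n$. Its members lie in $M$, and the partition it decides lies in $M[G_{\alpha_n}]$. As $q_n$ is good, some member forces that each of $X^0,X^1$ includes an interval of $\dot\Pi_n$ above $n$. Let $\dot p_{n+1}$ name such a member. The induction hypothesis for $\alpha_{n+1}$, applied to $\dot p_{n+1}\rest\alpha_{n+1}$, gives $q_{n+1}$.

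As usual $q'=\bigcup_nq_n$ forces every $\dot p_n$ into $\dot G_\beta$. Hence it is good.
\end{proof}

Given $p\in P_{\omega_2}$ and a name for an interval partition, take $M$ as in the lemma containing both of them and the list of partitions. The trivial condition of $P_0$ is good. By the lemma with $\alpha=0$ and $\beta=\omega_2$, some extension of $p$ forces that $X_{M\cap\omega_1}$ block-splits the partition. So in the final model every interval partition is block-split by some $X_\delta$.

Every infinite set meets all intervals of some partition, so $\{X_\delta:\delta<\omega_1\}$ is a splitting family. For infinite coinfinite $X_\delta$ let $g_\delta(n)$ be the least $l$ such that $[n,l)$ meets both $X^0_\delta$ and $X^1_\delta$. If one function $g$ eventually dominated all the $g_\delta$, then no $X_\delta$ would block-split a partition into intervals $[n,n')$ with $n'\ge g(n)$. Hence $\Gb=\Gs=\aleph_1$, and Theorem \ref{main} is proved. \qed

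\begin{remark}
The forcing protects partitions into two pieces, but not partitions into infinitely many. Let $\langle B_i:i<\omega\rangle$ be a partition of $\omega$ in the ground model of $Q$. Let a condition have a cube $t$ with $n$ generators and $\Xi(t)>0$. Then
\[
(\Xi\wedge\Xi_{\omega\setminus B_i})(t)\ge\Xi(t)-n\mu(B_i)>0
\]
for large $i$, so $\dot Z$ is forced to be almost disjoint from some $B_i$. Hence in the final model, for any $\aleph_1$ partitions of $\omega$ into infinitely many pieces, one infinite set is almost disjoint from a piece of each.
\end{remark}

\end{document}
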